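\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newcommand{\R}{{\bf R}}
\newcommand{\T}{{\bf T}}
\newcommand{\rme}{{\rm e}}
\newcommand{\rmd}{{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\pa}{\partial}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}
\newcommand{\Proof}{\noindent\underbar{Proof}{\hskip 0.1in}}
\title{FAILURE OF BACKWARD UNIQUENESS\\
FOR PARABOLIC EQUATIONS\\
WITH SMOOTH COEFFICIENTS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that a non-zero solution of a uniformly parabolic equation with
$C^\infty$ coefficients on a closed manifold can vanish after a finite
time. For scalar second order operators, backward uniqueness holds for all
smooth potentials if and only if the real and imaginary parts of the
principal symbol Poisson commute. In every even order from four onwards it
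fails for a real scalar equation whose leading term is a power of the
Laplacian. The solutions are assembled from JWKB modes with complex phase.
\vskip 0.1in
\noindent keywords: backward uniqueness, parabolic equations,
non-self-adjoint operators, JWKB method, pseudospectrum, finite time
extinction.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Backward uniqueness is the statement that a solution of a parabolic
equation which vanishes at some instant has vanished at all earlier
times. We study it for the equation
\begin{equation}\label{main}
\pa_t u+P(t)u+V(t,x)u=0
\end{equation}
on a closed manifold, where $P(t)$ is a strongly elliptic differential
operator of order $2m$. It holds if the coefficients are analytic in $t$,
because the solution is then analytic too \cite{Kom}. Without analyticity
the basic result is that of Lions and Malgrange \cite{LM}, who require
$P(t)$ to be self-adjoint up to terms of order $m$, with a self-adjoint
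part which is $C^1$ in $t$. Later work \cite{AN,BT,G,Kot,Kuk} either keeps
such a symmetry hypothesis or replaces it by a condition on a commutator.
The counterexamples of Miller \cite{Mi} and Mandache \cite{Ma} concern the
other hypothesis, regularity in time, whose sharp form was found by
Del Santo and Prizzi \cite{DP}. Their coefficients are not Lipschitz in $t$.
This leaves the question whether any symmetry is needed when the
coefficients are smooth. We know of no earlier proof or counterexample.

We show that it is needed. Theorem 3 gives the exact condition for scalar
operators of order two: if $p$ is the principal symbol of $P$, then
backward uniqueness holds for every smooth complex $V$ if and only if
\[
\{\Re p,\Im p\}\equiv 0.
\]
For example it fails for $P=-(1+i\sin x)\pa_x^2$ on the circle, and hence
for a real strongly parabolic system of two equations in one space
variable. Theorem 4 shows that it can fail even for a real scalar equation
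with a constant self-adjoint leading term. There is a real smooth $V$ such
that
\[
\pa_t u+\Delta^2u+\sin y\;\pa_x^3u+Vu=0
\]
has a non-zero smooth solution on the two-dimensional torus which vanishes
for $t\geq0$. In both theorems $V$ can be taken arbitrarily small in
$C^\infty$.

The mechanism is the one by which Davies \cite{D} proved spectral
instability for $-h^2\rmd^2/\rmd x^2$ plus a complex potential. A JWKB
function with a complex phase is a Gaussian approximate eigenfunction, at
an energy which may be far from the spectrum, and a change of scale
carries this to high energy. We use such modes to let the rate of decay of
a solution increase to infinity in a finite time. Zworski \cite{Z}
identified the hypothesis of \cite{D} with the bracket condition of
H\"ormander \cite{H}; see also \cite{DSZ}. Theorem 1 is a space-time
version of this known construction, proved here in the uniform form which
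we need.

The plan of adding up approximate solutions and absorbing the error into a
potential is classical in the local non-characteristic Cauchy problem
\cite{A,AB}, and was recently used to obtain real potentials for the wave
equation \cite{LLZ}. A local example would prove nothing here, since the
heat equation itself has local solutions which vanish after a finite time.
The solution must be built on the whole manifold, including any part on
which $P$ is self-adjoint. For this we use weights of the kind introduced
by Fursikov and Imanuvilov \cite{FI}. Theorem 2 turns the modes into an
exact solution with no analysis of its zero set. It combines random
coefficients with a device from stabilization theory, namely strong
damping outside a thin set \cite{BL}.

%%%%%%%%%%%%%%%%%%%%%%%%
\section{The modes}

Let $z=(s,x)\in\R\times\R^n$ and $D:=-i\pa_x$. On the set $|s|\leq1$,
$|x|\leq1$ we consider
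\[
Q:=h\pa_s+\sum_{|\alpha|\leq d}q_\alpha(z)(hD)^\alpha,\qquad 0<h\leq1.
\]
The smooth coefficients $q_\alpha$ may depend on $h$ and on other
parameters, provided each of their derivatives in $z$ is uniformly bounded.
As in \cite{D}, we do not expand them in $h$. We put
$q(z,\xi):=\sum q_\alpha(z)\xi^\alpha$, write $q=f+ig$ with $f,g$ real when
$\xi$ is real, and define
\begin{equation}\label{beta}
\beta:=f_s+\{g,f\}=f_s+g_\xi\cdot f_x-g_x\cdot f_\xi
=f_s+\Im(q_\xi\cdot\overline{q_x}).
\end{equation}
This is the rate at which the dissipation $f$ increases along the Hamilton
flow of $g$. All constants in this section depend only on $n$, $d$, the
bounds on the $q_\alpha$ and the number $\kappa$ below.

\begin{theorem}
For each $\kappa>0$ there exists $\delta_0>0$ with the following property.
Suppose that $\xi_0\in\R^n$, that $|\xi_0|\leq\kappa^{-1}$, and that
\begin{equation}\label{hyp}
|f|\leq\delta_0,\qquad |f_\xi|\geq\kappa,\qquad \beta\geq\kappa
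\end{equation}
at $(z,\xi)=(0,\xi_0)$. Then there is a smooth function $v$ supported in
$|z|\leq1/2$ such that $v(0)=1$ and, for all $\alpha$ and $N$,
\[
|\pa_z^\alpha v|\leq C_\alpha h^{-|\alpha|},\qquad
|\pa_z^\alpha Qv|\leq C_{\alpha,N}h^N.
\]
\end{theorem}

\Proof If $\delta_0$ is small we can move $\xi_0$ by $O(\delta_0)$ in the
direction of $f_\xi$ so that $f(0,\xi_0)=0$, while the other two
inequalities still hold with $\kappa/2$. We look for
$v=\chi a\,\rme^{i\varphi/h}$, where $\chi$ is a cut-off function. We have
\begin{equation}\label{conj}
\rme^{-i\varphi/h}Q(a\,\rme^{i\varphi/h})
=\big(i\varphi_s+q(z,\varphi_x)\big)a+h(\pa_sa+Sa),
\end{equation}
where $S$ is a differential operator in $x$ alone. Its coefficients are
polynomials in $h$, the $q_\alpha$ and the derivatives of $\varphi$.

We first solve the complex eikonal equation
\[
\varphi_s=iq(z,\varphi_x),\qquad
\varphi(0,x)=\xi_0\cdot x+\tfrac12x\cdot(G+i\gamma I)x
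\]
to infinite order at $s=0$. Here $\gamma>0$ and the real symmetric matrix
$G$ are uniformly bounded and will be chosen shortly. If
$\varphi\sim\sum s^j\varphi_j(x)$, the equation expresses $\varphi_{j+1}$
as a polynomial in the gradients of $\varphi_0,\ldots,\varphi_j$ and the
$s$-derivatives of the $q_\alpha$ at $s=0$. Each $\varphi_j$ is therefore
uniformly bounded in $C^\infty$. Borel's construction, with cut-offs which
depend only on these bounds, gives a function $\varphi$ with this Taylor
series which is uniformly bounded in $C^\infty$. In the same way we find
$a$, uniformly bounded in $C^\infty$, such that $a(0,x)=1$ and $\pa_sa+Sa$
vanishes to infinite order at $s=0$. Every derivative of the right-hand
side of (\ref{conj}) is then $O(|s|^N)$ for all $N$.

We now examine $\varphi$ at the origin, evaluating $q$ and its derivatives
at $(0,\xi_0)$. Both $\varphi_x=\xi_0$ and $\varphi_s=-g$ are real, and
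\[
\varphi_{sx}=i\big(q_x+(G+i\gamma I)q_\xi\big),\qquad
\varphi_{ss}=i(q_s+q_\xi\cdot\varphi_{sx}).
\]
Since $|f_\xi|\geq\kappa/2$, there is a uniformly bounded real symmetric
$G$ such that $Gf_\xi=\gamma g_\xi-f_x$. With this choice
$\varphi_{sx}=-(g_x+Gg_\xi+\gamma f_\xi)$ is real, and
\[
\Im\varphi_{ss}=f_s-f_\xi\cdot(g_x+Gg_\xi+\gamma f_\xi)
=\beta-\gamma|q_\xi|^2.
\]
We fix $\gamma$ so small that this is at least $\kappa/4$. As
$\Im\varphi_{xx}=\gamma I$, there are constants $c>0$ and $0<r\leq1/2$
such that
\[
\Im\varphi(z)\geq c|z|^2\qquad\mbox{for }|z|\leq r.
\]
Let $\chi$ be supported in $|z|\leq r$ and equal to $1$ for $|z|\leq r/2$.
The bounds on $v$ follow at once. In $\pa_z^\alpha Qv$ the terms in which
$\chi$ is differentiated are $O(h^{-|\alpha|}\rme^{-cr^2/4h})$. The others
are
\[
O\big(h^{-|\alpha|}|s|^N\rme^{-c|z|^2/h}\big)=O(h^{N/2-|\alpha|})
\]
for every $N$. This proves the theorem.

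%%%%%%%%%%%%%%%%%%%%%%%%
\section{Finite Time Extinction}

From now on $M$ is a closed connected Riemannian manifold of dimension
$n\geq1$, and $P=P(t)$ is a scalar differential operator of order $2m$ on
$M$ whose coefficients are smooth on $\R\times M$. Its principal symbol
satisfies $\Re p(t,x,\xi)>0$ for real $\xi\neq0$. We use two standard facts
\cite{F}. The first is G\aa rding's inequality: such an operator satisfies
$\Re(Pw,w)\geq c\|w\|_m^2-C\|w\|_0^2$, locally uniformly in $t$, where
$\|\cdot\|_k$ is the norm of $H^k(M)$. The second is that the forward
Cauchy problem for $\pa_t+P$, with smooth data and right-hand side, has a
unique smooth solution.

We say that $P$ {\em admits extinction} if there exist $t_1<0$ and
$u,V\in C^\infty([t_1,\infty)\times M)$ satisfying (\ref{main}) such that
\[
u=V=0\ \mbox{ for }t\geq0,\qquad
u(t,\cdot)\not\equiv0\ \mbox{ for }t_1\leq t<0.
\]
We work on $J\times M$, where $J:=[-\delta,0)$ and $0<\delta\leq1/2$, with
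the large parameter
\[
\lam(t):=t^{-2},\qquad \lam'=2\lam^{3/2}.
\]
A smooth function on $J\times M$ is called {\em tempered} if each of its
derivatives in $(t,x)$ is $O(\lam^K)$ for some $K$, which may depend on the
derivative. It is called {\em negligible} if each derivative is
$O(\lam^{-N})$ for every $N$. A negligible function extends smoothly by zero
to $t\geq0$. For a family of functions these terms mean that the bounds are
uniform over the family.

\begin{theorem}
Let $\Phi$ be a real tempered function such that $\Phi\geq\lam$ for $t$
close to $0$, and put
\[
L:=\rme^{\Phi}(\pa_t+P)\rme^{-\Phi}.
\]
Suppose that for each $z=(t_0,x_0)\in J\times M$ there is a smooth function
$v_z$, supported where $|t-t_0|\leq|t_0|/2$, such that $v_z(z)=1$. Suppose
also that the family $v_z$ is tempered and the family $Lv_z$ is negligible.
Then $P$ admits extinction. If $P$ has real coefficients then $u$ and $V$
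may be taken to be real.
\end{theorem}

\Proof If $P$ is real we replace $v_z$ by $\Re v_z$, and all the functions
constructed below are then real.

We have $L=\pa_t+P+R$, where $R$ is a differential operator in $x$ of order
at most $2m-1$ with tempered coefficients. Give $H^k(M)$ the inner product
$(w_1,w_2)_k:=((1-\Delta)^kw_1,w_2)$. For each integer $k\geq0$ there are
positive constants such that
\begin{equation}\label{gard}
\Re((P+R)w,w)_k\geq c_k\|w\|_{k+m}^2-C_k\lam^{K_k}\|w\|_0^2.
\end{equation}
Indeed G\aa rding's inequality applies to $(1-\Delta)^kP$, the contribution
of $R$ is at most a power of $\lam$ times $C\|w\|_{k+m}\|w\|_{k+m-1}$, and
we interpolate $\|w\|_{k+m-1}$ between $\|w\|_{k+m}$ and $\|w\|_0$. We fix
\[
K:=\max(K_0,1),\qquad \ell:=(n+2)K.
\]

We first construct an approximate solution which is rarely small. The bound
on the first derivatives of $v_z$ provides $b,c>0$ such that
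$|v_z|\geq1/2$ within a distance $c\lam(t_0)^{-b}$ of $z$. We cover each
slab $2^{-l-1}\delta\leq|t|\leq2^{-l}\delta$ by $O(2^{2lb(n+1)})$ such
balls, and list the corresponding functions, for all $l\geq0$, as
$v_1,v_2,\ldots$. At each point of $J\times M$ one of them has modulus at
least $1/2$. The number whose supports meet a given time $t$ is
$O(\lam(t)^{b(n+1)})$. Hence for any numbers $X_j\in[-1,1]$ the locally
finite sum
\[
U:=\sum_jX_jv_j
\]
is tempered and $F:=-LU$ is negligible. Put
\[
B_t:=\{x\in M:|U(t,x)|\leq2\lam(t)^{-\ell}\}.
\]
Let the $X_j$ be independent and uniformly distributed. Given $(t,x)$,
choose $j$ with $|v_j(t,x)|\geq1/2$ and condition on all the other
coefficients. The values of $X_j$ for which $x\in B_t$ lie in an interval
of length $8\lam^{-\ell}$, so this event has probability at most
$4\lam^{-\ell}$. By Fubini's theorem we can fix the $X_j$ so that
\begin{equation}\label{thin}
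\int_J\lam(t)^\ell\,|B_t|\,\rmd t<\infty,
\end{equation}
where $|B_t|$ is the volume of $B_t$.

We next correct $U$ by solving a damped equation. Let $\chi$ be smooth,
with $0\leq\chi\leq1$, $\chi=0$ on $[0,1]$ and $\chi=1$ on $[4,\infty)$. The
function
\[
W:=\lam^{K+1}\chi(\lam^{2\ell}|U|^2)
\]
is tempered and non-negative. It equals $\lam^{K+1}$ outside $B_t$, and
$|U|\geq\lam^{-\ell}$ on its support. Let $w$ be the smooth solution on
$J\times M$ of
\begin{equation}\label{damped}
(L+W)w=F,\qquad w(-\delta,\cdot)=0.
\end{equation}
We claim that $w$ is negligible.

Fix $N$ and put $Y:=\lam^{2N}\|w\|_0^2$. In what follows $C$ denotes
various constants which may depend on $N$. By (\ref{gard}) with $k=0$ and
the bound $\lam'/\lam\leq2\lam$,
\[
\tfrac12Y'\leq\lam^{2N}\Big(-c_0\|w\|_1^2
+\int_M(C\lam^K-W)|w|^2+\|F\|_0^2\Big).
\]
Outside $B_t$ the function $C\lam^K-W=C\lam^K-\lam^{K+1}$ is bounded above
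by a constant. On $B_t$, H\"older's inequality and the embedding of $H^1$
in $L^{2+2/n}$ give
\[
C\lam^K\int_{B_t}|w|^2\leq C'\lam^K|B_t|^{1/(n+1)}\|w\|_1^2.
\]
If $C'\lam^K|B_t|^{1/(n+1)}\leq c_0$, this is absorbed by the term
$-c_0\|w\|_1^2$. If not, then $1\leq C\lam^{K(n+1)}|B_t|$, so that
$\lam^K\leq C\lam^\ell|B_t|$. In either case
\[
Y'\leq C\big(1+\lam^\ell|B_t|\big)Y+C.
\]
By (\ref{thin}) and Gronwall's inequality $Y$ is bounded. Thus
$\|w\|_0=O(\lam^{-N})$ for every $N$.

Since $W$ is tempered, (\ref{gard}) also holds for $P+R+W$, with other
constants. Using it, and interpolating $\|w\|_k$ between $\|w\|_{k+m}$ and
$\|w\|_0$, we obtain
\[
\frac{\rmd}{\rmd t}\big(\lam^{2N}\|w\|_k^2\big)
\leq C\lam^{2N+K_k'}\|w\|_0^2+\lam^{2N}\|F\|_k^2
\]
for some $K_k'$. The right-hand side is bounded, so $\|w\|_k=O(\lam^{-N})$
for all $k$ and $N$. Sobolev's inequality now bounds the $x$-derivatives of
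$w$ pointwise, and (\ref{damped}) bounds those involving $t$ by induction.
This proves the claim.

Finally choose $t_1\in J$ so that $|w|\leq\lam^{-\ell}/2$ for $t\geq t_1$.
For such $t$ we have $|U+w|\geq\lam^{-\ell}/2$ on the support of $W$. We put
\[
u:=\rme^{-\Phi}(U+w),\qquad V:=\frac{Ww}{U+w},
\]
with $V:=0$ outside the support of $W$. Both functions are smooth and
negligible, and we extend them by zero. By (\ref{damped}),
\[
L(U+w)=-Ww=-V(U+w),
\]
which is (\ref{main}). Because $\lam^\ell$ is not integrable, (\ref{thin})
shows that $B_t\neq M$ for some $t$ arbitrarily close to $0$. At these times
$u(t,\cdot)\not\equiv0$. Forward uniqueness then implies that
$u(t,\cdot)\not\equiv0$ for every $t\in[t_1,0)$.

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Second Order Equations}

We now take $m=1$ and write $p=p_1+ip_2$, where $p_1$ and $p_2$ are real
quadratic forms in $\xi$. Since any instant may be chosen as the origin of
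time, the next theorem decides when backward uniqueness holds for all
smooth potentials. Part (i) is the logarithmic convexity argument of
\cite{AN,BT}, which we include to show that the condition is exact. Part
(ii) is the new assertion.

\begin{theorem}
Let $P$ have order two.

{\rm (i)} Suppose that $\{p_1,p_2\}$ vanishes identically for
$t_1\leq t\leq0$. If $u\in C^\infty([t_1,0]\times M)$ satisfies
$|\pa_tu+Pu|\leq C(|u|+|\nabla_x u|)$ and $u(0,\cdot)=0$, then $u=0$.

{\rm (ii)} Suppose that $\{p_1,p_2\}$ does not vanish identically at $t=0$.
Then $P$ admits extinction.
\end{theorem}

\Proof (i) Let $A(t)\geq1$ and $B(t)$ be symmetric second order operators
with smooth coefficients and principal symbols $p_1$ and $p_2$. Then
$u'+Au+iBu=F$, where $\|F\|_0^2\leq C(Au,u)$. The hypothesis implies that
$[A,B]$ has order at most two, so
\[
|(A'u,u)|+|([A,B]u,u)|\leq C(Au,u).
\]
On an interval where $u(t,\cdot)\not\equiv0$ put
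$\nu:=(Au,u)/\|u\|_0^2\geq1$. Then
\begin{align*}
\|u\|_0^2\,\nu'&=(A'u,u)-(i[A,B]u,u)-2\|(A-\nu)u\|_0^2+2\Re(F,(A-\nu)u)\\
&\leq C\nu\|u\|_0^2.
\end{align*}
So $\nu$ stays bounded as $t$ increases. Since
$(\log\|u\|_0^2)'\geq-C\nu$, the norm of $u$ cannot reach zero.

(ii) We apply Theorem 2 with
\[
\Phi(t,x):=\tfrac13|t|^{-3}+\eps\lam(t)\psi(x),
\]
where $\eps>0$ and the smooth real function $\psi$ are chosen below. The
first term has derivative $\lam^2$. Given $(t_0,x_0)$ we use coordinates
centred at $x_0$, obtained by translating one of finitely many fixed
charts, and put
\[
h:=t_0^2,\qquad t=t_0+hs.
\]
Then $h\lam(t)=(1+t_0s)^{-2}=1+O(h^{1/2})$ and $h^2\Phi_t=1+O(h^{1/2})$.
Since $\rme^\Phi D\rme^{-\Phi}=D+i\Phi_x$, the operator $Q:=h^2L$ has the
form considered in Section 2, with
\begin{equation}\label{limit}
q=q^0+O(h^{1/2}),\qquad q^0(x,\xi):=p(x,\xi+i\eps\psi'(x))-1.
\end{equation}
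Here and below $p$ is evaluated at $t=0$. The error terms refer to the
coefficients together with all their derivatives in $(s,x)$.

Let $\beta_\eps$ be the quantity (\ref{beta}) for $q^0$. Then
$\beta_0=\{p_2,p_1\}$ is a cubic form in $\xi$. With
$\zeta:=\xi+i\eps\psi'$ we have
\[
\beta_\eps=\Im(p_\xi\cdot\overline{p_x})(x,\zeta)
-\eps\,p_\xi(x,\zeta)\cdot\psi''\,\overline{p_\xi(x,\zeta)}.
\]
On the compact set $\Sigma:=\{(x,\xi):1/2\leq p_1(x,\xi)\leq2\}$ this gives
\begin{equation}\label{expand}
\beta_\eps=\beta_0+\eps\beta_1+O(\eps^2),\qquad
\beta_1\geq-p_\xi\cdot\psi''\,\overline{p_\xi}-C|\psi'|,
\end{equation}
where $C$ does not depend on $\psi$.

As $\beta_0$ is odd in $\xi$ and not identically zero, there are a
coordinate ball $\omega$ and a covector $e_0$, constant in those
coordinates, such that $\beta_0(x,e_0)>0$ on $\overline\omega$. Let $\theta$
be a smooth real function with no critical points outside $\omega$. Such a
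function plainly exists on the circle. For $n\geq2$ one takes a Morse
function and moves its finitely many critical points into $\omega$ by a
diffeomorphism, as in \cite{FI}. We put $\psi:=-\rme^{\sigma\theta}$. Then
\[
\beta_1\geq\sigma\rme^{\sigma\theta}\big(\sigma|\theta'\cdot p_\xi|^2-C\big)
\]
on $\Sigma$, with $C$ independent of $\sigma>0$. Also
$|\xi\cdot p_\xi|=2|p|\geq1$ on $\Sigma$. So $|\theta'\cdot p_\xi|$ has a
positive lower bound at the points of $\Sigma$ for which $x\notin\omega$ and
$\xi$ is a real multiple of $\theta'(x)$. We fix $\sigma$ so large that
$\beta_1$ has a positive lower bound at these points.

We now select a covector over each $x$. If $x\in\omega$ we put $e:=e_0$. If
$x\notin\omega$ we put $e:=\pm\theta'(x)$, with the sign chosen so that
$\beta_0(x,e)\geq0$. The equation $\Re q^0(x,re)=0$ is quadratic in $r$,
with positive leading coefficient and negative constant term. Let $r$ be its
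positive root and put $\xi_0:=re$. Uniformly in $x$,
\[
p_1(x,\xi_0)=1+O(\eps),\qquad \xi_0\cdot\pa_\xi\Re q^0(x,\xi_0)=2+O(\eps).
\]
For small $\eps$ it follows that $(x,\xi_0)\in\Sigma$ and that
$|\pa_\xi\Re q^0|$ is bounded below there. By (\ref{expand}) there is $c>0$
such that
\[
\beta_\eps(x,\xi_0)\geq
\begin{cases}
c-O(\eps)&\mbox{if }x\in\omega,\\
c\eps-O(\eps^2)&\mbox{if }x\notin\omega.
\end{cases}
\]
We fix $\eps$ so that both expressions are positive.

By (\ref{limit}), if $\delta$ is small enough then (\ref{hyp}) holds with
the same $\kappa$ for all $(t_0,x_0)\in J\times M$. Theorem 1 provides
functions $v_z$ with $v_z(z)=1$, supported where
$|t-t_0|\leq h/2\leq|t_0|/2$. On this set $\lam(t)$ is comparable to
$h^{-1}$, and $\pa_t=h^{-1}\pa_s$. The family $v_z$ is therefore tempered
and the family $Lv_z$ is negligible, so Theorem 2 applies.

\medskip
On the circle $p=a(t,x)\xi^2$ and
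$\{p_1,p_2\}=2\xi^3|a|^2\pa_x\arg a$. The criterion is then that $\arg a$
should not depend on $x$.

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Real Equations of Higher Order}

A real second order operator is covered by Theorem 3(i). In higher order
the situation is different. Near a high frequency in one direction, a real
term of order $2m-1$ acts as an imaginary potential in the transverse
direction, and the operator studied in \cite{D} appears. We write
$\T:=\R/2\pi{\bf Z}$.

\begin{theorem}
Let $m\geq2$ and let $b$ be a non-constant smooth real function on $\T$.
Then the operator
\[
P:=(-\Delta)^m+b(y)\,\pa_x^{2m-1},\qquad (x,y)\in\T^2,
\]
admits extinction with real $u$ and $V$.
\end{theorem}

\Proof Choose an open interval $\omega\subset\T$ on whose closure
$b'\neq0$, and a smooth real function $\psi$ on $\T$ such that $\psi''=-1$
outside $\omega$. We apply Theorem 2 with
\[
\Phi(t,y):=\frac{|t|^{1-4m}}{4m-1}+\eps\lam(t)^{1/2}\psi(y).
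\]
The first term has derivative $\lam^{2m}$. Given $z=(t_0,x_0,y_0)$, let $k$
be the integer such that $1\leq\lam(t_0)-k<2$, and put
\[
h:=k^{-1/2},\qquad t=t_0+k^{3/2-2m}s,\qquad E:=2m(\lam(t_0)-k).
\]
Thus $2m\leq E<4m$. For $|s|\leq1$ we have
\begin{equation}\label{slow}
\lam(t)=\lam(t_0)+O(k^{3-2m})=\lam(t_0)+O(h^2),
\end{equation}
because $m\geq2$. It follows that
\[
k^{1-2m}\Phi_t=k+E+O(h^2),\qquad h\Phi_y=\eps\psi'+O(h^2).
\]
As before, the error terms include all derivatives in $(s,y)$.

Let $b_1:=(-1)^{m-1}b$. On functions of the form $\rme^{ikx}v(s,y)$ the
operator $k^{1-2m}(\pa_t+P)$ acts on $v$ as
\[
h\pa_s+h^{-2}\big(1+h^2(hD_y)^2\big)^m+ib_1
=h\pa_s+k+m(hD_y)^2+ib_1+O(h^2),
\]
where the last term is $h^2$ times a polynomial in $hD_y$ with bounded
coefficients. After conjugation by $\rme^\Phi$ the two terms equal to $k$
cancel. Hence $k^{1-2m}L(\rme^{ikx}v)=\rme^{ikx}Qv$, where $Q$ has the form
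considered in Section 2 with $n=1$, and
\[
q=q^0+O(h),\qquad
q^0(y,\eta):=m(\eta+i\eps\psi'(y))^2+ib_1(y)-E.
\]
The real part of $q^0$ vanishes at
\[
\eta=\pm\big(E/m+\eps^2\psi'(y)^2\big)^{1/2}.
\]
We choose the sign so that $\eta b_1'(y)\leq0$. Then $|\eta|\geq\sqrt2$,
$|\pa_\eta\Re q^0|=2m|\eta|$, and the quantity (\ref{beta}) for $q^0$ is
\[
2m|\eta b'(y)|-4m^2\eps\,\psi''(y)\,|\eta+i\eps\psi'(y)|^2.
\]
Outside $\omega$ this is at least $8m^2\eps$. In $\omega$ it is at least
$2m\min_{\overline\omega}|b'|-O(\eps)$. We fix $\eps>0$ so that the latter
bound is positive. If $\delta$ is small enough, (\ref{hyp}) then holds
uniformly for $z\in J\times\T^2$.

Let $v$ be the function given by Theorem 1 in the variables $(s,y-y_0)$,
and put $v_z:=\rme^{ik(x-x_0)}v$. Then $v_z(z)=1$ and $v_z$ is supported
where $|t-t_0|\leq|t_0|/2$. On that set $k=h^{-2}$ is comparable to
$\lam(t)$. So the family $v_z$ is tempered and the family $Lv_z$ is
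negligible. Since $P$ is real, Theorem 2 gives the result.

\medskip
The estimate (\ref{slow}) fails for $m=1$, as Theorem 3(i) requires. The
hypothesis on $b$ cannot be dropped either. If $b$ is constant then the
symmetric and skew parts of $P$ commute, and the proof of Theorem 3(i)
gives backward uniqueness for every bounded $V$. Adding variables on which
nothing depends extends Theorem 4 to every torus of dimension at least two.

\medskip
\noindent\underbar{Note} Let $\chi\in C_c^\infty(-2,2)$ equal $1$ on
$[-1,1]$. Since $V$ vanishes to infinite order at $t=0$, the potentials
$\chi(t/\tau)V$ tend to zero in $C^\infty(\R\times M)$ as $\tau\to0+$, and
$u$ solves the corresponding equation for $t\geq-\tau$. So the potential in
Theorems 3 and 4 may be taken arbitrarily small, and with compact support in
time. If $P$ is independent of $t$, the periodic extension of such a
potential gives a smooth time-periodic equation whose period map is not
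injective. In the same case the autonomous semilinear system
\[
\pa_t\rho+(-\Delta)^m\rho=1,\qquad \pa_tu+Pu+V(\rho,x)u=0
\]
has a smooth nonlinearity, and its two distinct solutions $(t,u)$ and
$(t,0)$ merge at $t=0$. We have not treated manifolds with boundary, nor
determined how much Gevrey regularity of $V$ is compatible with extinction.

%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
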